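# The Lévy transformation is exact

Claude

*Autonomous unpublished manuscript*

> The Lévy transformation $B\mapsto\int\operatorname{sgn}(B)\,dB$ preserves the Wiener measure. We prove that it is exact, hence ergodic and mixing, and that correlations of smooth cylinder functions decay polynomially. The tools are the spectral sets of Brownian functionals and a count of the records set by the last zeros of the iterates. It follows that a divergent continuous martingale having the same law as its Lévy transform is an Ocone martingale.

## Introduction

Subtract from the absolute value of a Brownian motion its local time at zero. By a theorem of Lévy, the result is again a Brownian motion. We thus get a measure preserving map $T$ of the Wiener space. It forgets the signs of the excursions and retains everything else. Does any information survive infinitely many steps? In particular, is $T$ ergodic? The latter question is posed in the book of Revuz and Yor [9, Chap. VI].

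Dubins and Smorodinsky [3] proved that a modification of $T$ for the simple random walk is a Bernoulli shift. Dubins, Émery and Yor [2] showed that ergodicity of $T$ is equivalent to a characterization of Ocone martingales. Malric proved that the zeros of the iterates are dense [5], and that almost every orbit is dense in the path space [6]. Brossard and Leuridan [1] gave another proof of the density of orbits. Prokaj [7, 8] found conditions on the small values of the iterates that imply mixing, and even exactness, and left open whether they hold. These are the strongest earlier results known to me.

Our main result is that $T$ is exact, with a polynomial rate.

The argument has parallels in Tsirelson's work [11] on unitary Brownian motions, which does not deal with $T$. There a functional is studied through its spectral set, a random set of times, and the decisive question is whether this set can accumulate. To answer it, the set is produced by an auxiliary Markov process. At each of a sequence of stopping times there is a chance of at least $1/2$ that no further point occurs, so $k$ points cost $2^{-k}$ [11, Lemma 4.16]. Spectral sets are also constrained there by measure preserving rearrangements of the path [11, Sect. 5].

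Our argument runs in the opposite direction. For a Brownian motion the spectral sets are known to be finite, and we show that a nonconstant functional surviving all the iterations would need spectral sets accumulating at their last point. Our Markov process is the sequence of iterates read backwards. The bound $2^{-k}$ applies to chains of $k$ iterates at which a certain rearrangement is unavailable. No theorem of [11] is needed, since the spectral measure is explicit here.

Two ingredients are due to others. Reading the iterates backwards is the method of [1, 5, 6]. The rearrangement is Prokaj's [7]: reflect the path at a zero of one iterate, when the earlier iterates are far from zero. The main new point is that such zeros abound.

The reason is, roughly, that $e>2$. A Brownian path observed backwards from a fixed time switches between the two ends of its range about $\log N$ times while the range grows from $1/N$ to $1$. We attach to each of the first $N$ iterates an address written in terms of these switches. Only about $2^{\log N}$ iterates can have an address along which no reflection is available, and this is much less than $N$.

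Sect. 1 states the results. Sect. 2 reduces them to an estimate for a product of signs. Sect. 3 describes the last zeros of the iterates, Sect. 4 counts the addresses, and Sect. 5 performs the reflections. Two elementary lemmas on the Brownian range are proved in the Appendix.

**Definition.** Let $B=(B_t)_{t\ge0}$ be the coordinate process on the Wiener space. The *Lévy transformation* is given, almost surely, by
$$(TB)_t=\int_0^t\operatorname{sgn}(B_u)\,dB_u .$$
We write $B^n=T^nB$ and $h^n_t=\prod_{k<n}\operatorname{sgn}(B^k_t)$, with $\operatorname{sgn}0=1$. Thus $dB^n=h^n\,dB$.

## 1. Ergodicity versus exactness

Denote by $(\mathcal F_t)$ the augmented filtration of $B$, by $(\mathcal G^n_t)$ that of $B^n$, and by $\mathcal G^n$ the $\sigma$-field generated by the whole path $B^n$. Then $\mathcal G^0\supset\mathcal G^1\supset\cdots$. Random variables are real. The letters $c,C$ stand for positive absolute constants that may change from line to line.

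**1.1 Note.** We use the following classical facts [9, Chaps. VI and XII]. If $L^n$ is the local time of $B^n$ at zero, then
$$B^{n+1}_t=|B^n_t|-L^n_t,\qquad L^n_t=-\min_{u\le t}B^{n+1}_u .$$
Hence $\mathcal G^{n+1}$ is generated by $|B^n|$. Given $|B^n|$, the signs of the excursions of $B^n$ are independent and symmetric. Finally, $T$ commutes with Brownian scaling.

**1.2 Definition.** The transformation $T$ is *exact* if $\bigcap_n\mathcal G^n$ contains only events of probability $0$ or $1$.

An exact transformation is ergodic and mixing of all orders, and its natural extension is a K-automorphism [10]. The proof of the following result is completed at the end of Sect. 5.

**1.3 Theorem.** *The Lévy transformation is exact.*

The rate is expressed through the spectral measure of [11, Sect. 2]. Every $f\in L_2(\mathcal G^0)$ has an Itô representation and a chaos expansion,
$$f=\mathbb Ef+\int_0^\infty K_t\,dB_t=\mathbb Ef+\sum_{n\ge1}\int_{t_1<\dots<t_n}f_n(t_1,\dots,t_n)\,dB_{t_1}\cdots dB_{t_n}.$$

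**1.4 Definition.** The *spectral measure* $\mu_f$ is the measure on finite subsets of $(0,\infty)$ that gives mass $(\mathbb Ef)^2$ to the empty set and has density $f_n^2$ on the sets $\{t_1<\dots<t_n\}$. For $0<\delta\le1$, let $\mathcal S_\delta$ consist of the sets with $n\ge2$ and $t_{n-1}>(1-\delta)t_n$.

The total mass of $\mu_f$ is $\|f\|_2^2$. The last point of a finite set is isolated, so $\mu_f(\mathcal S_\delta)\to0$ as $\delta\to0$.

**1.5 Theorem.** *Let $N\ge1$ and $\delta=N^{-1/100}$. For every $f\in L_2(\mathcal G^0)$,*
$$\big\|\mathbb E(f\,|\,\mathcal G^N)-\mathbb Ef\big\|_2\le\mu_f(\mathcal S_\delta)^{1/2}+CN^{-c}\Big(\int_0^\infty\|K_t\|_4^2\,dt\Big)^{1/2}.$$

**1.6 Corollary.** *Let $f=\varphi(B_{t_1},\dots,B_{t_k})$, where $\varphi\in C^2$ has bounded first and second derivatives. There is $C_f<\infty$ such that for all $g\in L_2(\mathcal G^0)$ and $N\ge1$,*
$$|\operatorname{Cov}(f,g\circ T^N)|\le C_f\,N^{-c}\,\|g\|_2 .$$

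The next statement is the one shown in [2] to be equivalent to ergodicity.

**1.7 Corollary.** *Let $M$ be a continuous local martingale with $M_0=0$ and $\langle M\rangle_\infty=\infty$. If $\int\operatorname{sgn}(M)\,dM$ has the same law as $M$, then $M$ is an Ocone martingale. That is, $M_t=W_{\langle M\rangle_t}$ for a Brownian motion $W$ independent of $\langle M\rangle$.*

**1.8 Note.** The spectral term in Theorem 1.5 cannot be dropped. Take
$$f^{(k)}=\int_0^1K_t\,dB_t,\qquad K_t=\sqrt{2k}\,\big(B_t-B_{\lfloor kt\rfloor/k}\big).$$
Then $\|f^{(k)}\|_2=1$, and $\|K_t\|_4$ is bounded uniformly in $k$ and $t$. The integrand of $f^{(k)}\circ T^N$ equals $K_t$ unless one of $B^0,\dots,B^{N-1}$ vanishes between $\lfloor kt\rfloor/k$ and $t$. So, for fixed $N$, we have $\|f^{(k)}\circ T^N-f^{(k)}\|_2\to0$ as $k\to\infty$, and the left-hand side in Theorem 1.5 tends to $1$.

The exponents are not optimized. The argument does not decide whether $T$ is a Bernoulli shift.

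## 2. Spectral sets and the product of signs

All the results follow from one estimate, proved in Sects. 3–5.

**2.1 Theorem.** *For $N\ge1$, $t>0$ and $0\le s\le(1-N^{-1/100})\,t$,*
$$\big\|\mathbb E(h^N_t\,|\,\mathcal F_s\vee\mathcal G^N_t)\big\|_1\le CN^{-c}.$$

**2.2 Lemma.** *Let $K'_t=\mathbb E(K_t\,|\,\mathcal F_{(1-\delta)t})$. Then $\int_0^\infty\|K_t-K'_t\|_2^2\,dt=\mu_f(\mathcal S_\delta)$.*

*Proof.* For almost every $t$, the chaos coefficients of $K_t$ are $f_n(t_1,\dots,t_{n-1},t)$. The conditional expectation keeps the constant term and the part where $t_{n-1}\le(1-\delta)t$. Integrate the square of the remaining part. ∎

**Proof of Theorem 1.5.** Let $g=\mathbb E(f|\mathcal G^N)-\mathbb Ef$. The Itô representation for $B^N$ gives
$$g=\int J\,dB^N=\int Jh^N\,dB,$$
where $J$ is $(\mathcal G^N_t)$-predictable and $\int\|J_t\|_2^2\,dt=\|g\|_2^2$. Put
$$Y_t=\mathbb E(h^N_t\,|\,\mathcal F_{(1-\delta)t}\vee\mathcal G^N_t).$$
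Since $|Y_t|\le1$, Theorem 2.1 gives $\|Y_t\|_4\le CN^{-c}$. We have
$$
\begin{aligned}
\|g\|_2^2=\mathbb E(fg)&=\int\mathbb E\big((K_t-K'_t)J_th^N_t\big)\,dt+\int\mathbb E(K'_tJ_tY_t)\,dt\\
&\le\int\|J_t\|_2\,\big(\|K_t-K'_t\|_2+\|K_t\|_4\|Y_t\|_4\big)\,dt .
\end{aligned}
$$
Apply the Cauchy–Schwarz inequality and Lemma 2.2. ∎

**Proof of Theorem 1.3.** If $K$ is bounded and vanishes for large $t$, Theorem 1.5 gives $\mathbb E(f|\mathcal G^N)\to\mathbb Ef$ in $L_2$. Such $f$ are dense, so the convergence holds for all $f\in L_2$. If $f$ is measurable with respect to every $\mathcal G^N$, it follows that $f=\mathbb Ef$. ∎

**Proof of Corollary 1.6.** By Clark's formula,
$$K_t=\sum_{j:\,t_j\ge t}\mathbb E\big(\partial_j\varphi(B_{t_1},\dots,B_{t_k})\,\big|\,\mathcal F_t\big).$$
It is bounded, vanishes for large $t$, and is a Lipschitz function of $(B_{t_j\wedge t})_j$, uniformly in $t$. Comparing it with the same function of $(B_{t_j\wedge(1-\delta)t})_j$, we get $\|K_t-K'_t\|_2^2\le C_f\,\delta$. Thus $\mu_f(\mathcal S_\delta)\le C_f\,\delta$, with another $C_f$. Since $g\circ T^N$ is $\mathcal G^N$-measurable, Theorem 1.5 gives the claim. ∎

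**Proof of Corollary 1.7** (following [2]). Let $W$ be the Dambis–Dubins–Schwarz Brownian motion of $M$. The martingale $\int\operatorname{sgn}(M)\,dM$ has bracket $\langle M\rangle$ and Brownian motion $TW$. Hence $(W,\langle M\rangle)$ and $(TW,\langle M\rangle)$ have the same law. For bounded measurable $f,g$, the number $\mathbb E\big(f(T^nW)\,g(\langle M\rangle)\big)$ therefore does not depend on $n$. Averaging over $n$ and using the ergodic theorem, we see that it equals $\mathbb Ef(W)\cdot\mathbb Eg(\langle M\rangle)$. ∎

## 3. From last zeros to turning points

By scaling, it suffices to prove Theorem 2.1 for $t=1$. In this section paths are restricted to $[0,1]$.

Call a continuous path *regular* if neither $0$ nor $1$ is a point of local extremum, and its values at the points of local extremum are nonzero and pairwise distinct. Almost surely all the $B^k$ are regular and satisfy $B^k_1\ne0$. We work on this event.

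Two paths are *parallel* on $[v,1]$ if their sum or their difference is constant there. We write
$$\operatorname{osc}(w;v)=\max_{[v,1]}w-\min_{[v,1]}w .$$

Let $g_k\in(0,1)$ be the last zero of $B^k$, and let
$$H_k=\max_{[g_k,1]}|B^k|=\operatorname{osc}(B^k;g_k).$$
Note 1.1 has two consequences:
$$B^{k+1}\text{ attains its minimum over }[0,1]\text{ at }g_k;\tag{3.1}$$
$$\text{if }g_j\le v\text{ for all }i\le j<n,\text{ then }B^i,\dots,B^n\text{ are parallel on }[v,1].\tag{3.2}$$

**3.3 Definition.** Let $w$ be regular. Let $u_0<u_1$ be the two points where it attains its extreme values over $[0,1]$. For $j\ge1$, if $u_j$ is a point of maximum, let $u_{j+1}$ be the point of minimum of $w$ over $[u_j,1]$, and vice versa. The $u_j$ are the *turning points* of $w$. They form a set $\mathcal A(w)$.

By regularity, $u_j$ and $u_{j+1}$ are the only points where $w$ attains its extreme values over $[u_j,1]$. Also $u_j\uparrow1$, since $\operatorname{osc}(w;u_j)=|w(u_j)-w(u_{j+1})|\to0$.

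**3.4 Lemma.** *Let regular paths $w,w'$ be parallel on $[v,1]$, where $v<1$. Suppose that $w$ attains one of its extreme values over $[v,1]$ at $v$. Then $\mathcal A(w)\cap(v,1)=\mathcal A(w')\cap(v,1)$.*

*Proof.* Changing signs, we may assume that $w-w'$ is constant on $[v,1]$, and that both paths attain their maximum over $[v,1]$ at $v$.

Let $u_j$ be the first turning point of $w$ strictly after $v$. It is the unique point of maximum, or the unique point of minimum, over an interval containing $[v,1]$. (The interval is $[u_{j-1},1]$, or $[0,1]$ if $j=0$.) The first case is impossible, because $w(v)\ge w(u_j)$. So $u_j$ is the unique point of minimum over $[v,1]$.

The same holds for $w'$. The subsequent turning points are determined by the path on $[u_j,1]$. ∎

**3.5 Lemma.** *Let $k<n$, and suppose that $g_j\le g_k$ for all $k<j<n$. Then these inequalities are strict, and $g_k\in\mathcal A(B^n)$.*

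*Proof.* Suppose that $g_j=g_k$ for some $j\in(k,n)$, and take the least such $j$. By (3.2), $B^{k+1}$ and $B^j$ are parallel on $[v,1]$ for some $v<g_k$. By (3.1), $B^j$ then has a local extremum at its zero $g_j$, contrary to regularity.

For the second claim use induction on $n-k$. If $n=k+1$, it follows from (3.1). Otherwise choose $j\in(k,n)$ with the largest $g_j$. Then $g_j\in\mathcal A(B^n)$ by the induction hypothesis, and $B^{k+1}$ is parallel to $B^n$ on $[g_j,1]$. By (3.1), $B^n$ attains an extreme value over $[g_j,1]$ at the point $g_k>g_j$. So $g_k$ is the turning point of $B^n$ that follows $g_j$. ∎

**3.6 Definition.** (a) An index $k\ge i$ is a *record from $i$* if $g_k>g_j$ for all $i\le j<k$. In particular, $i$ itself is one.

(b) Let $v_k$ be the last time before $g_k$ at which $|B^k|=H_k$, if there is one. The index $k$ is *crossing* if either

- $v_k$ exists and $B^k_{v_k}B^k_1<0$, or
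- $v_k$ does not exist and $B^k_1<0$.

The second alternative only serves to make the conditional probability of crossing exactly $1/2$.

**3.7 Lemma.** *Let $k>i$ be a crossing record from $i$. Then*
$$|B^j_{g_k}|\ge H_k\quad\text{and}\quad H_j\ge2H_k\qquad\text{for all }i\le j<k .$$

*Proof.* If $v_k$ did not exist, $B^k$ would attain its minimum $-H_k$ after $g_k$. By (3.1) we would have $g_{k-1}>g_k$, and $k$ would not be a record.

So $v_k$ exists. The range of $B^k$ over $[v_k,1]$ is $[-H_k,H_k]$, and $|B^k|<H_k$ on $(v_k,g_k]$.

We claim that $g_j\le v_k$ for all $i\le j<k$. Otherwise take the largest $j$ in this range with $g_j>v_k$. Then $B^{j+1}$ is parallel to $B^k$ on $[v_k,1]$, and (3.1) gives $|B^k_{g_j}|=H_k$. This is impossible, since $v_k<g_j<g_k$.

Hence, for $i\le j<k$, the path $B^j$ has no zero in $(v_k,1]$, and $B^j=B^j_{g_k}\pm B^k$ on $[v_k,1]$. As $B^k$ takes every value of $(-H_k,H_k)$ on $(v_k,1]$, we get $|B^j_{g_k}|\ge H_k$. Finally, $H_j\ge\operatorname{osc}(B^j;v_k)=2H_k$. ∎

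## 4. A counting argument

The variables $g_k,H_k,v_k$ are functions of $|B^k|$, so they are $\mathcal G^{k+1}$-measurable. The event that $k$ is crossing belongs to $\mathcal G^k$. Since $v_k$ and $1$ lie in different excursions, Note 1.1 gives
$$\mathbb P(k\text{ is crossing}\mid\mathcal G^{k+1})=\tfrac12 .\tag{4.1}$$

Thus a fair coin is tossed at each step when the iterates are read backwards. However, the records from $0$ are not stopping times for this reading. We shall cover them by a small family of stopping times.

From now on $N$ is large; bounded values of $N$ are absorbed in the constants. Put
$$x=N^{-1.05},\qquad A=\lceil1.1\log N\rceil .$$
Each $B^k_1$ is standard normal, whence
$$\mathbb P\Big(\min_{k<N}|B^k_1|<x\Big)\le N^{-0.05}.\tag{4.2}$$
Let $\nu(w)$ be the number of $u\in\mathcal A(w)$ with $\operatorname{osc}(w;u)\ge x$. The following lemma is proved in the Appendix.

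**4.3 Lemma.** $\mathbb P(\nu(B)>A)\le CN^{-c}$.

**4.4 Definition.** An *address* of length $m\ge1$ is a sequence $r=(r_0,\dots,r_{m-1})$ of nonnegative integers. It determines random indices $N=n_0>n_1>\dots>n_m\ge0$ as follows.

- Let $z_1$ be the turning point of $B^N$ preceded by exactly $r_0$ turning points.
- Given $z_l$, let $n_l$ be the largest $k<n_{l-1}$ with $g_k=z_l$.
- Given $n_l$ with $1\le l<m$, let $z_{l+1}$ be the point $z\in\mathcal A(B^{n_l})$ such that $z<g_{n_l}$ and the interval $(z,g_{n_l})$ contains exactly $r_l$ points of $\mathcal A(B^{n_l})$.

If all these objects exist, the address is *valid* and *leads to* $n_m$. In that case $Q_r$ denotes the number of crossing indices among $n_1,\dots,n_m$.

The next lemma is our counterpart of [11, Lemma 4.16].

**4.5 Lemma.** *For every address $r$ of length $m$ and every $\lambda\in(0,1)$,*
$$\mathbb E\big(\lambda^{Q_r};\ r\text{ is valid}\big)\le\Big(\frac{1+\lambda}2\Big)^m .$$

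*Proof.* We have $\{n_l=k\}\in\mathcal G^{k+1}$ for $l\ge1$, by induction on $l$. Indeed, on $\{n_{l-1}=n\}$ with $n>k$, the point $z_l$ is a function of $B^n$. The path $B^n$ and the times $g_k,\dots,g_{n-1}$ are all $\mathcal G^{k+1}$-measurable.

Let $Z_l$ be $\lambda$ to the power of the number of crossing indices among $n_1,\dots,n_l$ if $n_l$ exists, and $0$ otherwise. Put $Z_0=1$. The variable $Z_{l-1}1_{\{n_l=k\}}$ is $\mathcal G^{k+1}$-measurable. By (4.1),
$$\mathbb EZ_l=\frac{1+\lambda}2\sum_k\mathbb E(Z_{l-1};\,n_l=k)\le\frac{1+\lambda}2\,\mathbb EZ_{l-1}.$$
Iterate this $m$ times. ∎

Call an address *short* if $r_0\le A$ and $r_1+\dots+r_{m-1}\le A$. Its length $m$ is not restricted. For $0\le i<N$, let $Q(i,N)$ be the number of crossing records from $i$ that are less than $N$.

**4.6 Lemma.** *Let $0\le i<N$. Suppose that $\nu(B^i)\le A$, $\nu(B^N)\le A$, and $|B^k_1|\ge x$ for all $k<N$. Then some short valid address $r$ leads to $i$ and satisfies $Q_r=Q(i,N)$.*

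*Proof.* List the records from $i$ that are less than $N$ as $k_1>\dots>k_m=i$, and put $k_0=N$.

For $0\le l<m$, Lemma 3.5 applies to the pair $k_{l+1}<k_l$. It shows that $g_{k_{l+1}}\in\mathcal A(B^{k_l})$, and that $k_{l+1}$ is the largest index below $k_l$ having this last zero. Therefore the address
$$r_0=\operatorname{card}\big(\mathcal A(B^N)\cap[0,g_{k_1})\big),\qquad r_l=\operatorname{card}\big(\mathcal A(B^{k_l})\cap(g_{k_{l+1}},g_{k_l})\big)\quad(1\le l<m)$$
is valid, with $n_l=k_l$ for all $l$. It remains to see that it is short.

Let $1\le l<m$. By (3.2), $B^{k_l}$ is parallel to $B^i$ on $[g_{k_{l+1}},1]$. The left end of this interval is a turning point of $B^{k_l}$. By Lemma 3.4 we may replace $\mathcal A(B^{k_l})$ with $\mathcal A(B^i)$ in the formula for $r_l$. The intervals $(g_{k_{l+1}},g_{k_l})$ are disjoint, so
$$r_1+\dots+r_{m-1}\le\operatorname{card}\big(\mathcal A(B^i)\cap[0,g_{k_1})\big).$$

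Both $B^i$ and $B^N$ are parallel to $B^{k_1}$ on $[g_{k_1},1]$. Their oscillation there is $H_{k_1}\ge|B^{k_1}_1|\ge x$. Hence $r_0\le\nu(B^N)\le A$ and $r_1+\dots+r_{m-1}\le\nu(B^i)\le A$. ∎

**4.7 Theorem.** $\mathbb P\big(Q(0,N)\le0.04\log N\big)\le CN^{-c}$.

*Proof.* Write $b=0.04\log N$ and $p=\mathbb P(Q(0,N)\le b)$. Since $T$ preserves the measure, $Q(i,N)$ has the law of $Q(0,N-i)$, which does not exceed $Q(0,N)$. So $\mathbb P(Q(i,N)\le b)\ge p$ for every $i<N$.

Sum over $i$, and use (4.2) together with Lemmas 4.3 and 4.6. A valid address leads to only one index, therefore
$$Np\le CN^{1-c}+\sum_{r\text{ short}}\mathbb P(r\text{ is valid},\ Q_r\le b).$$

There are $(A+1)\binom{A+m-1}{A}$ short addresses of length $m$. By Lemma 4.5 with $\lambda=1/10$, the last sum is at most
$$10^{b}(A+1)\sum_{m\ge1}\binom{A+m-1}{A}\Big(\frac{11}{20}\Big)^m\le10^{b}(A+1)\Big(\frac{20}9\Big)^{A+1}.$$
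Now $0.04\log10<0.093$ and $1.1\log(20/9)<0.879$. So this expression is at most $CN^{0.98}$. Divide by $N$. ∎

## 5. A reflection argument

Fix $s\le1-N^{-1/100}$. Let $\gamma_u=B_{1-u}-B_1$ for $u\le1$, and continue $\gamma$ to a Brownian motion on $[0,\infty)$ on an enlarged probability space. Let $\theta(y)$ be the first time at which the range of $\gamma$ has length $y$.

The next lemma, proved in the Appendix, converts heights into durations.

**5.1 Lemma.** *There is a constant $D\ge1$ with the following property. For every integer $M\ge1$, with probability at least $1-2e^{-M}$, all but at most $M/200$ of the integers $m\in[0,M)$ satisfy*
$$D^{-1}4^{-m}\le\theta(2^{-m-1})\le\theta(2^{-m})\le D4^{-m}.\tag{5.2}$$

Put $a=1/(4\sqrt D)$.

**5.3 Definition.** A time $u\in[s,1)$ is *eligible* if there is $n<N$ such that
$$B^n_u=0,\qquad|B^j_u|\ge2a\sqrt{1-u}\quad\text{for all }j<n .$$

Times of this kind were introduced in [7]. The eligible times form an adapted set, closed in $[s,1)$.

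**5.4 Lemma.** *With probability at least $1-CN^{-c}$, there are at least $0.01\log N$ integers $m$ for each of which some eligible time $u$ satisfies*
$$D^{-1}4^{-m}\le1-u\le D4^{-m}.$$

*Proof.* Take $M=\lceil2\log N\rceil$. Outside an event of probability $CN^{-c}$, all of the following hold:

- $Q(0,N)>0.04\log N$;
- $|B^k_1|\ge x$ for all $k<N$;
- $\operatorname{osc}(B;0)\le\log N$;
- the conclusion of Lemma 5.1.

To each crossing record $k\in[1,N)$ from $0$, assign the integer $m$ with $2^{-m-1}\le H_k<2^{-m}$. By Lemma 3.7, different $k$ get different $m$. Since $H_k\ge x$, we have $m<M$. By (3.2), $H_k=\operatorname{osc}(B;g_k)$, and so
$$\theta(2^{-m-1})\le1-g_k\le\theta(2^{-m}).$$

We discard three groups of these integers.

- The negative ones. There are $O(\log\log N)$ of them, because $H_k\le\log N$.
- Those $m\ge0$ that violate (5.2). There are at most $0.01\log N+1$.
- Those $m\ge0$ with $D4^{-m}>N^{-1/100}$. There are at most $0.01\log N$ for large $N$.

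For large $N$, at least $0.01\log N$ integers remain. For each of them the time $u=g_k$ satisfies the stated bounds, and $u\ge s$. It is eligible, since Lemma 3.7 gives
$$|B^j_u|\ge H_k\ge2^{-m-1}\ge2a\sqrt{1-u}\qquad\text{for all }j<k .$$
∎

In particular, with probability at least $1-CN^{-c}$, one of the first $N$ iterates vanishes in $[1-N^{-1/100},1]$. This is a quantitative form of Malric's theorem [5].

**Proof of Theorem 2.1.** We make successive trials. Let $\tau_1$ be the first eligible time. Given $\tau_l<1$, let
$$\zeta_l=\inf\big\{u>\tau_l:\ |B_u-B_{\tau_l}|=a\sqrt{1-\tau_l}\,\big\},$$
and let $\tau_{l+1}$ be the first eligible time in $[\zeta_l,1)$. A time that does not exist is set to $\infty$. All these are $(\mathcal F_t)$-stopping times.

Trial $l$ *succeeds* on the event $E_l=\{\tau_l<1<\zeta_l\}$. The events $E_l$ are disjoint. Let $F$ be the complement of their union.

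*A successful trial balances the sign.* Let $\widetilde B$ be the Brownian motion obtained by reflecting $B$ at $\tau_l$. That is, $\widetilde B_u=B_u$ for $u\le\tau_l$, and $\widetilde B_u=2B_{\tau_l}-B_u$ afterwards. The iterates of $B$ and $\widetilde B$ agree up to $\tau_l$. Hence the two motions have the same $\tau_l$, the same $\zeta_l$, and the same event $E_l$.

Suppose that $\tau_l<1$, and let $n$ be the index of Definition 5.3 at $\tau_l$. Induction on $j\le n$ shows that for $u\in[\tau_l,\zeta_l]$,
$$B^j_u-B^j_{\tau_l}=h^j_{\tau_l}(B_u-B_{\tau_l})=-\big(\widetilde B^j_u-B^j_{\tau_l}\big).$$
Indeed, for $j<n$ these increments are smaller than $|B^j_{\tau_l}|$ in absolute value. So $B^j$ and $\widetilde B^j$ both keep the sign of $B^j_{\tau_l}$, which gives the formula for $j+1$.

For $j=n$ we get $\widetilde B^n=-B^n$ on $[\tau_l,\zeta_l]$. Consequently $\widetilde B^j=B^j$ on $[0,\zeta_l]$ for all $j>n$.

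Thus, on $E_l$, the reflection changes the sign of $h^N_1$, while it preserves $B$ on $[0,s]$ and $B^N$ on $[0,1]$. Since $\widetilde B$ and $B$ have the same law,
$$\mathbb E(h^N_1G;\,E_l)=0$$
for every bounded $\mathcal F_s\vee\mathcal G^N_1$-measurable $G$. Take for $G$ the sign of the conditional expectation of $h^N_1$, and sum over $l$. We obtain
$$\big\|\mathbb E(h^N_1\,|\,\mathcal F_s\vee\mathcal G^N_1)\big\|_1\le\mathbb P(F).\tag{5.5}$$

*Failed trials cover few scales.* Let $\chi$ be the exit time of a standard Brownian motion from $(-1,1)$. It has a bounded density and unbounded support. Given $\mathcal F_{\tau_l}$, on $\{\tau_l<1\}$, the ratio $(\zeta_l-\tau_l)/(1-\tau_l)$ has the law of $a^2\chi$. So every trial succeeds with the same positive conditional probability. Almost surely there are finitely many trials, and $\zeta_l\ne1$ for each of them.

For a failed trial put
$$\xi_l=\log\frac{1-\tau_l}{1-\zeta_l}.$$
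By dominated convergence we can fix $\kappa\in(0,1/2)$ so small that
$$q:=\mathbb E\big(e^{\kappa}(1-a^2\chi)^{-\kappa};\ a^2\chi<1\big)<1 .$$
On $F$, let $\Sigma=\sum_l(1+\xi_l)$, the sum being over all trials made. Splitting according to the number of trials and conditioning successively, we get
$$\mathbb E(e^{\kappa\Sigma};\,F)\le\sum_{k\ge0}q^k=\frac1{1-q}.\tag{5.6}$$

On $F$, the intervals $[\tau_l,\zeta_l)$ cover all eligible times. If one such interval contains the times of Lemma 5.4 for two integers $m,m'$, then $4^{|m-m'|}\le D^2e^{\xi_l}$. So it accounts for at most $C(1+\xi_l)$ of these integers.

Therefore $\Sigma\ge c\log N$ on the intersection of $F$ with the event of Lemma 5.4. By (5.6) and Markov's inequality, $\mathbb P(F)\le CN^{-c}$. In view of (5.5), this proves Theorem 2.1, and with it the results of Sect. 1. ∎

## Appendix

Both proofs use the strong Markov property at times when $\gamma$ is at an end of its range. The underlying facts are classical; see [4] for the process $\theta$.

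**Proof of Lemma 4.3.** Let $\sigma_0=\theta(x)$. At time $\sigma_j$ the path $\gamma$ is at one end of its range. Let $\sigma_{j+1}$ be the first later time at which it reaches the other end, and let $\rho_j$ be the length of the range at $\sigma_j$.

For $y\ge1$, the inequality $\rho_{j+1}\ge y\rho_j$ means that $\gamma$ moves $(y-1)\rho_j$ outwards before it moves $\rho_j$ inwards. This has conditional probability $1/y$. Hence $\log(\rho_A/x)$ is a sum of $A$ independent exponential variables of mean $1$.

Each turning point $u$ counted by $\nu(B)$ gives a time $1-u\in[\sigma_0,1]$ at which $\gamma$ is at an end of its range. Consecutive turning points give opposite ends. During $[\sigma_j,\sigma_{j+1})$ only one end is visited, so this interval contains at most one such time.

Thus $\nu(B)>A$ implies $\sigma_A\le1$, and then $\rho_A\le\operatorname{osc}(B;0)$. It follows that
$$\mathbb P(\nu(B)>A)\le\mathbb P\big(\operatorname{osc}(B;0)>N^{0.02}\big)+\mathbb P\big(\log(\rho_A/x)\le1.07\log N\big).$$
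The first term is a Gaussian tail. The second is at most $CN^{-c}$ by Chernoff's bound, since $A\ge1.1\log N$. ∎

**Proof of Lemma 5.1.** By the strong Markov property, symmetry and scaling, the variables
$$\eta_j=4^j\big(\theta(2^{-j})-\theta(2^{-j-1})\big),\qquad j\ge0,$$
are positive, independent and identically distributed. Since $\eta_0$ does not exceed the exit time of $\gamma$ from $(-1,1)$, we have $\Lambda:=\mathbb Ee^{\alpha\eta_0}<\infty$ for some $\alpha>0$.

Consider
$$V=\sum_{m=0}^{M-1}4^m\theta(2^{-m})=\sum_{j\ge0}w_j\eta_j ,$$
where $0\le w_j\le4/3$ and $\sum_jw_j=4M/3$. Jensen's inequality gives $\mathbb Ee^{3\alpha V/4}\le\Lambda^M$. So there is a constant $C_0$ such that $V\le C_0M$ with probability at least $1-e^{-M}$. In that case, if $D\ge400\,C_0$, the last inequality of (5.2) fails for at most $M/400$ values of $m$.

The first inequality of (5.2) can fail only if $\eta_{m+1}<4/D$. These events are independent, and their common probability $p_D$ tends to $0$ as $D\to\infty$. The probability that at least $M/400$ of them occur is at most $2^Mp_D^{M/400}$. For large $D$ this is at most $e^{-M}$. ∎
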